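\documentclass[conference,11pt,onecolumn,letterpaper]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newenvironment{pf}{\par\smallskip\noindent\emph{Proof:} }{\hfill$\square$\par\smallskip}
\newcommand{\E}{\mathbf{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\FI}{\mathcal{F}_{\rm I}}
\newcommand{\FC}{\mathcal{F}_{\rm C}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\nrm}[1]{[\![#1]\!]}

\begin{document}

\title{\Large\bf Gaussian Broadcast Channels with Feedback: Uncomputability of
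Capacity, and Connections of Communication, Estimation, and Matrix Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The feedback capacity of a finite-order Gaussian channel with one receiver is the
value of a finite-dimensional optimization problem. So is every weighted sum
capacity of the multi-antenna Gaussian broadcast channel without feedback. This
paper shows that no such characterization exists for the Gaussian broadcast
channel with feedback: its capacity region is uncomputable. No algorithm
approximates the weighted sum capacity to within any fixed number of nats, and no
algorithm produces outer bounds that converge to the region. This holds for
memoryless channels with rational gains, independent white noises, and a total
power constraint. It holds with six multi-antenna receivers, and also with
arbitrarily many receivers having one complex antenna each. If the noises may be
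correlated, however slightly, then the sum capacity is already uncomputable. The
proof identifies a feedback gain with the solvability of a linear system in
orthogonal matrices of unrestricted size. A solution gives a Kalman filter code
whose state matrices are multiples of the unknowns. Conversely, any code that
attains the same rates, linear or not, yields an approximate solution, built from
the error covariances of an auxiliary estimation problem. The theorem
MIP$^*$\,=\,RE then links the capacity to the halting problem.
\end{abstract}

\section{Introduction}\label{sec:intro}

Gaussian channels with noiseless feedback and a single receiver are by now well
understood. \cite{sk} gave linear codes for the white Gaussian channel (the
Schalkwijk-Kailath codes, in short the SK codes), and \cite{cp} expressed the
capacity of channels with memory as a limit of finite-horizon problems. Liu and
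Elia \cite{liuelia} organized the optimal code around a Kalman filter that tracks
an unstable system. They bounded the dimension of that system by the order of the
channel, and they expected their viewpoint to be useful for multiuser feedback
problems. The finite-dimensional theory was developed further in
\cite{kim,gattami,skh,faysabag}, and the capacity is now the value of a convex
program, also with several antennas.

The Gaussian broadcast channel without feedback is equally well understood.
\cite{wss} proved that dirty paper coding achieves its capacity region for any
number of receivers and antennas. This region, too, can be computed to any
accuracy.

The Gaussian broadcast channel \emph{with} feedback has been studied since
\cite{ol}, which extended the SK codes to two receivers, showed that feedback
enlarges the capacity region, and gave an outer bound. \cite{kramer} treated more
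receivers by modulating the SK signals, and \cite{elia,amf} designed such codes by
control methods. \cite{glsw} found large gains when the noises are strongly
correlated. \cite{asw} proved a duality with the multiple access channel for
linear codes. None of these works gives the capacity region in general.

The natural goal is a formula that contains both \cite{wss} and the
single-receiver theory. In this paper we prove that there is none. No algorithm
can approximate the capacity region from the channel matrix, the noise
covariance, and the power budget. In fact no algorithm can list upper bounds that
converge to the capacity. This excludes every finite-dimensional optimization
formula, convex or not, and every effective hierarchy of outer bounds.

Other capacity problems are known to be algorithmically unsolvable. \cite{epg}
treated finite-state channels, \cite{majumdar} their feedback capacity, and
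\cite{li} network coding. The closest result is the recent preprint \cite{gnet} on
the uncomputability of the capacity of memoryless Gaussian networks. None of these
results is used here. Our channel has one transmitter, one hop, no memory, and one
private message for each receiver. Its capacity region without feedback is known,
so the difficulty is caused by feedback alone. To our knowledge, no result of this
kind was available for it.

The mechanism is the following. Give each receiver its own SK code, and let the
receivers share a weak common disturbance. An SK signal is a linear function of
past noise, so the signals of different users become slightly correlated. Each
user may rotate its state by an orthogonal matrix of any size without changing its
rate. The rotations determine the correlations, and the correlations determine the
transmit power. Minimizing the power is thus an optimization over orthogonal
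matrices of unrestricted size. Moments of unitary matrices were related to the
Connes embedding problem in \cite{kirchberg,dj}, and \cite{mip} implies that such
optimization problems are unsolvable.

The main work is to show that nonlinear codes cannot do better. A nonlinear code
has no state matrices. We recover them as conditional covariances in an auxiliary
filtering problem. The tools are the relation between mutual information and
minimum mean-squared error (MMSE) \cite{gsv}, the dependence balance argument
\cite{hw,kg}, and Gaussian observations at a random signal-to-noise ratio (SNR),
as in stochastic localization \cite{eldan,em}. The resulting inequality can be
viewed as a matrix version of the maximal correlation bound \cite{wits} that
tolerates a small amount of additional dependence.

Section \ref{sec:model} defines the channels. Section \ref{sec:sol} states the
problem, the coding scheme, and the theorems. Section \ref{sec:ach} analyzes the
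scheme. Section \ref{sec:nec} gives the estimation inequality, and Section
\ref{sec:conv} derives the converse from it. Section \ref{sec:unc} proves
uncomputability, and Section \ref{sec:concl} concludes.

\textbf{Notations:} Logarithms are natural. We write $M'$ for the transpose, $M^*$
for the conjugate transpose, $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ for
the Frobenius norm. A \emph{contraction} is a matrix of operator norm at most one.
We write $y^t$ for $(y_1,\dots,y_t)$, $\bbP_X$ for the law of $X$, and $\gamma$
for the standard Gaussian law. A matrix $M$ that acts on one channel use acts on
$m$ channel uses as $M\otimes I_m$, and we keep the symbol $M$ for this action.
The \emph{total correlation} of $\Omega=(\Omega_1,\dots,\Omega_K)$ is
$\TC(\Omega):=D(\bbP_\Omega\|\prod_k\bbP_{\Omega_k})$. Its conditional version is
averaged over the conditioning variable.

\section{Channel model}\label{sec:model}

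\subsection{Gaussian broadcast channel with feedback}

At time $t$ the transmitter sends a real vector $u_t$, and receiver $k$ observes
\begin{equation}
y_{k,t}=H_ku_t+n_{k,t}.
\end{equation}
The stacked noise vectors are independent over time, with law $\calN(0,K_n)$ and
$K_n$ positive definite. The matrix $H$ is formed by stacking the $H_k$. We speak
of \emph{independent noises} if $K_n=I$. A complex channel is treated as a real
channel of twice the dimension.

The messages $W_k$ are independent and uniform. The input $u_t$ is a function of
all messages and of all outputs before time $t$. A code of length $n$ must satisfy
$\frac1n\sum_t\E|u_t|^2\le\calP$, and receiver $k$ decodes $W_k$ from $y_k^n$
alone. The \emph{feedback capacity region} is the closure of the set of rate
tuples achievable with vanishing error probability. It is compact and convex, and
it is closed under lowering rates. It is therefore determined by the
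\emph{weighted sum capacities}
\[
C_\mu:=\max\sum_k\mu_kR_k,\qquad \mu_k\in[0,1],
\]
where the maximum is over the region. We write $C_{\rm sum}$ when all weights
equal one.

\subsection{Two test channels}\label{sub:test}

Fix integers $K\ge2$ and $r\ge1$, and an orthogonal projector $\Pi$ on $\bbR^{Kr}$
with rational entries. A vector $x\in\bbR^{Kr}$ is split into blocks
$x_1,\dots,x_K\in\bbR^r$, whose mean is denoted $\bar x$. For rational $q>0$ and
$0<\theta<1$, let
\begin{equation}\label{eq:par}
\begin{gathered}
v:=\theta^2,\qquad \eta:=\theta^3,\qquad g:=\theta^{-4},\qquad
\bar\eta:=2\eta+\eta^2,\qquad p:=\tfrac1r\tr\Pi,\\
P:=(1+v)(1+q)-1,\qquad b:=qp+3Kv,\qquad \calP:=r(KP+\bar\eta b).
\end{gathered}
\end{equation}
Below, $z_0,\dots,z_K$ are independent white noises with law $\calN(0,I_r)$.

\textbf{Channel $\FI$ (independent noises).} There are $K+1$ receivers. With
$x:=(I+\eta\Pi)^{-1}u$,
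\begin{equation}\label{eq:FI}
y_k=x_k+z_k\quad(1\le k\le K),\qquad y_0=g\bar x+z_0 .
\end{equation}
The power budget is $\calP$.

\textbf{Channel $\FC$ (common noise).} There is no receiver $0$. Instead there is
a further independent white noise $\zeta\sim\calN(0,vI_r)$, common to all
receivers as in \cite{ol}. We put $x:=(I+\eta\Pi)^{-1}u+(\zeta,\dots,\zeta)$, and
again $y_k=x_k+z_k$. The power budget is
$\calP-\E|(I+\eta\Pi)(\zeta,\dots,\zeta)|^2$, which is positive and rational.

In both channels the power constraint is equivalent to
\begin{equation}\label{eq:power}
\frac1{rn}\sum_{t=1}^n\Big(\E|x_t|^2+\bar\eta\,\E|\Pi x_t|^2\Big)\le KP+\bar\eta b .
\end{equation}
The \emph{target rates} are
\begin{equation}
R^*:=\tfrac r2\log(1+q)\ \text{ for receivers }1,\dots,K,\qquad
R_0^*:=\tfrac r2\log(1+g^2v)\ \text{ for receiver }0 .
\end{equation}
In $\FI$, the signal intended for receiver $0$ will play the role that the common
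noise plays in $\FC$.

\section{Problem formulation and the solution}\label{sec:sol}

\subsection{Problem formulation}

We ask for an algorithm whose input is a rational description $(H,K_n,\calP,\mu)$
and whose output is $C_\mu$ to a prescribed accuracy. There is no limit on its
running time. A weaker request is an \emph{outer-bounding algorithm}. Such an
algorithm prints, for each input, an infinite list of rational upper bounds on
$C_\mu$ whose infimum is $C_\mu$.

We relate both requests to the following quantity.

\begin{definition}
For $\Pi$ as in Section \ref{sub:test}, let
\begin{equation}
\nu(\Pi):=\inf\ \frac1{rm}\|\Pi U\|^2 ,
\end{equation}
where the infimum is over all $m\ge1$ and all $U=[U_1',\dots,U_K']'$ whose blocks
$U_k$ are orthogonal matrices of size $rm$.
\end{definition}

Thus $\nu(\Pi)=0$ means that the linear system $\Pi U=0$ can be solved to any
accuracy in orthogonal matrices. For example, take $K=3$ and $r=1$, and let all
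entries of $\Pi$ equal $1/3$. The system is $U_1+U_2+U_3=0$. It has no solution
for $m=1$. For $m=2$ it is solved by the rotations through multiples of $2\pi/3$,
which are the Fourier modulations of \cite{kramer}. In general there is no way to
tell whether a solution exists.

\begin{prop}\label{prop:halt}
There is an algorithm that maps each Turing machine to a triple $(K,r,\Pi)$ such
that $\nu(\Pi)=0$ if and only if the machine halts. We may also require either one
of the following:

i) $r=2$, and $\Pi$ is complex linear on $\bbR^{2K}=\bbC^K$;

ii) $K=5$.
\end{prop}

\begin{pf} See Appendix \ref{app:halt}. \end{pf}

\subsection{The coding scheme}\label{sub:scheme}

\textbf{The basic recursion}

Consider a vector channel $y_\ell=\xi_\ell+n_\ell$, $\ell=0,\dots,T$, with
independent noises $n_\ell\sim\calN(0,\sigma^2I)$. Fix an SNR $q$ and an
orthogonal matrix $U$, and let $a:=\sqrt{1+q}$. To send a point $\omega$ of the
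unit cube, the encoder uses
\begin{equation}\label{eq:sk}
\xi_0=\omega,\qquad \xi_1=\sqrt q\,Un_0,\qquad
\xi_{\ell+1}=aU\Big(\xi_\ell-\frac q{1+q}\,y_\ell\Big)=\frac1aU(\xi_\ell-qn_\ell).
\end{equation}
This is the error recursion of a Kalman filter with state matrix $aU$, as in
\cite{liuelia}. For $\ell\ge1$, the signal $\xi_\ell$ depends only on earlier noise
and has law $\calN(0,q\sigma^2I)$.

Substituting $n_0=y_0-\omega$ and iterating the first form of the recursion, we
get $\xi_{T+1}=\sqrt q\,a^TU^{T+1}(\Lambda(y)-\omega)$ for a linear map $\Lambda$.
Hence
\begin{equation}\label{eq:dec}
\Lambda(y)-\omega\sim\calN(0,\sigma^2a^{-2T}I).
\end{equation}
Messages are points of the grid of spacing $1/\lfloor a^T/T\rfloor$. The decoder
rounds $\Lambda(y)$ to this grid, modulo one. The rate per dimension and per step
tends to $\log a$, and the error probability is $O(e^{-T^2/(8\sigma^2)})$.

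\textbf{The code for $\FC$}

Fix orthogonal matrices $U_1,\dots,U_K$ of size $rm$. A \emph{round} consists of
$m$ channel uses. User $k$ runs (\ref{eq:sk}) in $\bbR^{rm}$, one step per round,
with matrix $U_k$ and noise $\zeta_\ell+z_{k,\ell}$. The transmitter sends
$u=(I+\eta\Pi)\xi$, so that
\begin{equation}\label{eq:x}
x_{k,\ell}=\xi_{k,\ell}+\zeta_\ell .
\end{equation}

\textbf{The code for $\FI$}

We again use (\ref{eq:x}), but now the transmitter generates $\zeta$ and uses it to
serve receiver $0$. Run $T$ copies of the preceding code, with independent
messages, and interleave them. A \emph{frame} consists of one header symbol
followed by $T$ symbols, one from each copy and all at the same position in the
code. The values $\xi_k$ in a frame depend only on earlier rounds, so they are
known when the frame begins.

In each frame, run (\ref{eq:sk}) for receiver $0$ in $\bbR^r$, with $U=I$, SNR
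$g^2v$, and noise $z_0$. The header is $x_k=\omega/g$ for all $k$. In the $i$th
symbol after the header, $g\zeta$ is the $i$th signal of this recursion. Receiver
$0$ also sees the interference $g\bar\xi$, which adds $\Lambda(g\bar\xi)$ to its
estimate. The transmitter therefore takes $\omega$ to be the message point minus
$\Lambda(g\bar\xi)$, modulo one. This way of cancelling known interference follows
\cite{mw,dirty}.

\subsection{Main theorems}

\begin{theorem}\label{th:code}
Fix $K$, $r$, $\Pi$, and $q$.

i) If $q\,\nu(\Pi)<K$, then for every $\theta$ the tuple $(R_0^*,R^*,\dots,R^*)$
lies in the feedback capacity region of $\FI$, and $C_{\rm sum}(\FC)\ge KR^*$.

ii) If $q\,\nu(\Pi)\ge3K$, then for all sufficiently small $\theta$ this tuple lies
outside the feedback capacity region of $\FI$, and $C_{\rm sum}(\FC)<KR^*$.
\end{theorem}

\begin{theorem}\label{th:main}
Fix any $c>0$ and $\epsilon>0$. For each of the following quantities, there is no
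outer-bounding algorithm, and no algorithm approximates the quantity to within $c$
nats.

i) The weighted sum capacity $C_\mu$ of Gaussian broadcast channels with feedback
and independent noises. This remains true for channels with six receivers. It also
remains true for complex channels with single-antenna receivers.

ii) The sum capacity $C_{\rm sum}$ of Gaussian broadcast channels with feedback
whose matrices $H$ and $K_n$ are within $\epsilon$ of the identity in operator
norm. This remains true for channels with five receivers. It also remains true for
complex channels with single-antenna receivers.
\end{theorem}

Part i) of Theorem \ref{th:code} is proved in Section \ref{sec:ach}, and part ii)
in Sections \ref{sec:nec} and \ref{sec:conv}. Theorem \ref{th:main} is proved in
Section \ref{sec:unc}.

\section{Achievability of the target rates}\label{sec:ach}

Assume $q\,\nu(\Pi)<K$. Choose $m$ and $U$ such that $\nu_U:=\|\Pi U\|^2/(rm)$
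satisfies $q\nu_U<K$, and use the codes of Section \ref{sub:scheme}.

In the code for $\FI$, each value of $\zeta$ has law $\calN(0,vI)$ and depends only
on the noise $z_0$ in its own frame. The values seen by one copy come from
different frames. They are therefore independent of each other, of
$z_1,\dots,z_K$, and of the messages. Each copy thus has exactly the same
statistics as the code for $\FC$.

There are $O(T)$ decoding decisions in all, so the error probability vanishes by
(\ref{eq:dec}) and the union bound. The rates tend to $R^*$ and $R_0^*$. It remains
to check (\ref{eq:power}). The headers and the round $\ell=0$ have bounded power
and occupy a vanishing fraction of the time, so we may ignore them.

Each coordinate of (\ref{eq:x}) has variance $q(1+v)+v=P$. Up to a transient that
decays geometrically,
\[
x_{k,\ell}=\zeta_\ell-\frac qa\sum_{i\ge0}a^{-i}U_k^{\,i+1}
\big(\zeta_{\ell-1-i}+z_{k,\ell-1-i}\big).
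\]
We split $\E|\Pi x_\ell|^2/(rm)$ into contributions from independent sources.
\begin{itemize}
\item The terms in $z$ are independent across $k$ and have covariance $qI$. They
contribute $qp$.
\item The term $\zeta_\ell$ contributes at most $Kv$.
\item The term in $\zeta_{\ell-1}$ contributes $\frac{q^2}{1+q}v\nu_U<Kv$.
\item The earlier terms in $\zeta$ contribute at most
$Kv\frac{q^2}{1+q}\sum_{i\ge1}a^{-2i}<Kv$.
\end{itemize}
The total is strictly less than $b$. Hence (\ref{eq:power}) holds for large $T$,
and Theorem \ref{th:code} i) follows.

\section{Necessity of orthogonal matrices}\label{sec:nec}

This section contains the step that produces matrices from an arbitrary code. It
concerns $K$ parties, of which the $k$th holds a random element $\Omega_k$. Let
$d=rn$. Let $G_k$ and $F_k$ be $\bbR^d$-valued functions of $\Omega_k$, with
$G_k\sim\calN(0,I_d)$. For $0<v<1/K$ define a law $\bbP^*$ for $\Omega$ by
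\begin{equation}\label{eq:tilt}
d\bbP^*:=Z^{-1}\exp\Big(\frac v2\sum_{j\ne k}G_j'G_k\Big)\prod_kd\bbP_{\Omega_k},
\qquad Z:=\big[(1+v)^{K-1}(1-(K-1)v)\big]^{-d/2}.
\end{equation}
Under $\bbP^*$ the parties are coupled only through the $G_k$, which are jointly
Gaussian with correlation close to $v$.

Let $\Pi_{jk}$ denote the blocks of $\Pi$. For a vector or matrix $f$ with blocks
$f_1,\dots,f_K$, each having $d$ rows, put
\[
\phi(f):=\sum_{j\ne k}\tr\big(f_j'\Pi_{jk}f_k\big).
\]
The matrix of this quadratic form has operator norm at most one.

\begin{prop}\label{prop:est}
Suppose that, for a constant $c_0$,
\begin{equation}\label{eq:hyp}
\TC(\Omega)+\sum_kD(\bbP_{F_k}\|\gamma)\le c_0v^2d,\qquad
\Delta:=D(\bbP_\Omega\|\bbP^*)\le c_0v^{5/2}d .
\end{equation}
Then, as $v\to0$,
\begin{equation}
\frac1d\,\E\phi(F)\ \ge\ v\big(\nu(\Pi)-p\big)-O\big(v\,(\log(1/v))^{-1/4}\big).
\end{equation}
The implied constant depends only on $K$ and $c_0$.
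\end{prop}

\begin{remark}\rm
Suppose the $G_k$ are jointly Gaussian with correlation $v$, and $F_k=U_kG_k$ with
$U_k$ orthogonal. Then $\E\phi(F)/d=v(\|\Pi U\|^2/d-p)$. The proposition says that
no other choice is better to first order. Uniformity in $d$ is essential. The
hypotheses allow the parties to share a secret key whose length is proportional to
$d$, and such a key can hide all correlation between $F_k$ and $G_k$. For this
reason the matrices are taken to be \emph{conditional} covariances.
\end{remark}

\begin{pf}
We use the facts (\ref{eq:filt})--(\ref{eq:maxent}) and Lemma \ref{lem:cov} from
Appendix \ref{app:filt}. Let $S:=\sum_kG_k$ and $M:=2I-\Pi$, so that
$I\preceq M\preceq2I$. Introduce the observations
\[
V_s:=sS+B_s,\qquad \tilde V_\sigma:=\sigma M^{1/2}F+\tilde B_\sigma,
\qquad 0\le s,\sigma\le v,
\]
where $B$ and $\tilde B$ are standard Brownian motions, independent of each other
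and of $\Omega$. By (\ref{eq:hyp}) and (\ref{eq:maxent}), $\E|F|^2=O(d)$. Then
(\ref{eq:immse}) gives
\begin{equation}\label{eq:info}
I(\Omega;\tilde V_\sigma)=O(\sigma d),\qquad
I(\Omega;V_s,\tilde V_\sigma)=O\big((s+\sigma)d\big).
\end{equation}
Let $\hat F_{s,\sigma}:=\E[F|V_s,\tilde V_\sigma]$ and
$\Sigma_k:=\Cov(F_k|V_s,\tilde V_\sigma)$. Conditioning raises the mean divergence
from $\gamma$ by the mutual information. So (\ref{eq:maxent}) gives
\begin{equation}\label{eq:small}
\E|\hat F_{s,\sigma}|^2+\sum_k\E\|\Sigma_k^{1/2}-I\|^2=O\big((v^2+s+\sigma)d\big).
\end{equation}
For fixed $\sigma$, orthogonality of martingale increments and (\ref{eq:filt})
yield
\begin{equation}\label{eq:split}
\E\phi(F)=\E\phi(\hat F_{0,\sigma})+\E\phi(F-\hat F_{v,\sigma})
+\int_0^v\E\phi(\Gamma)\,ds,
\end{equation}
where $\Gamma$ has the $d\times d$ blocks
$\Gamma_k:=\Cov(F_k,S|V_s,\tilde V_\sigma)$. We average (\ref{eq:split}) over
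$\sigma\in[0,v]$ with the probability density
\[
w(\sigma):=\frac1{L(\sigma_0+\sigma)},\qquad \sigma_0:=v^{3/2},\qquad
L:=\log(1+v^{-1/2}),
\]
and bound the three terms in turn.

1) \emph{The initial term.} The mean of $\sigma_0+\sigma$ under $w$ is $v/L$. By
(\ref{eq:small}), the average of the first term is $O(vd/L)$.

2) \emph{The residual term.} The likelihood of $V_v$ is proportional to
$\exp(V_v'S-\frac v2|S|^2)$, which cancels the coupling in (\ref{eq:tilt}). So
under $\bbP^*$ the parties are independent given $V_v$. Total correlation is the
least divergence from a product law, and the chain rule gives
$\TC(\Omega|V_v)\le\Delta$. Therefore
\begin{equation}\label{eq:db}
0\le\TC(\Omega|V_v,\tilde V_\sigma)\le\Delta+I(\Omega;\tilde V_\sigma|V_v)
-\sum_kI(\Omega_k;\tilde V_\sigma|V_v).
\end{equation}
Put $f:=F-\hat F_{v,\sigma}$ and
$h_k:=\E[M^{1/2}f|\Omega_k,V_v,\tilde V_\sigma]$. By (\ref{eq:immse}), the
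derivative in $\sigma$ of the right side of (\ref{eq:db}) is
\[
\tfrac12\Big(\E f'Mf-\sum_k\E|h_k|^2\Big).
\]
Let $f^{(k)}$ be $f$ with all blocks except the $k$th set to zero. It is a function
of $(\Omega_k,V_v,\tilde V_\sigma)$. Expanding $\E|h_k-M^{1/2}f^{(k)}|^2\ge0$ and
summing over $k$, we obtain
\[
\sum_k\E|h_k|^2\ge2\,\E f'Mf-\sum_k\E f_k'M_{kk}f_k .
\]
The off-diagonal blocks of $M$ are $-\Pi_{jk}$, so the derivative is at most
$\frac12\E\phi(f)$. Hence the integral of $\E\phi(f)$ over every interval
$[0,\sigma]$ is at least $-2\Delta$. Since $w$ is decreasing, integration by parts
gives
\[
\int_0^vw(\sigma)\,\E\phi(f)\,d\sigma\ \ge\ -2\Delta\,w(0)\ \ge\ -2c_0vd/L .
\]

3) \emph{The main term.} We show that each $\Gamma_k$ is close to a contraction.
Let
\[
\hat S_k:=\E[S|\Omega_k,V_s,\tilde V_\sigma],\qquad
\Theta_k:=\Cov(\hat S_k|V_s,\tilde V_\sigma).
\]
Since $F_k$ is a function of $\Omega_k$, we have
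$\Gamma_k=\Cov(F_k,\hat S_k|V_s,\tilde V_\sigma)$. A joint covariance matrix is
positive semidefinite, so
\begin{equation}\label{eq:factor}
\Gamma_k=\Sigma_k^{1/2}C_k\Theta_k^{1/2}\quad\text{for a contraction }C_k .
\end{equation}

Under $\prod_k\bbP_{\Omega_k}$, the vector $S$ has law $\calN(0,KI)$, and given
$\Omega_k$ it has law $\calN(G_k,(K-1)I)$. The true conditional laws of $S$, given
$\tilde V_\sigma$ and given $(\Omega_k,\tilde V_\sigma)$, have mean divergence from
these two laws at most
\[
\TC(\Omega)+I(\Omega;\tilde V_\sigma)=O\big((\sigma_0+\sigma)d\big).
\]
Apply Lemma \ref{lem:cov} to both conditionings. We have
\[
\Theta_k=\Cov(S|V_s,\tilde V_\sigma)
-\E\big[\Cov(S|\Omega_k,V_s,\tilde V_\sigma)\,\big|\,V_s,\tilde V_\sigma\big]
\]
and $\frac K{1+Ks}-\frac{K-1}{1+(K-1)s}=1+O(v)$. It follows that
\begin{equation}\label{eq:theta}
\int_0^v\E\|\Theta_k-I\|^2ds=O\big((\sigma_0+\sigma)d\big).
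\end{equation}

Next fix $s$. As a function of $\sigma$, the $k$th block of $\hat F_{s,\sigma}$ is
a martingale with diffusion matrix $\Cov(F_k,F|V_s,\tilde V_\sigma)M^{1/2}$. The
norm of this matrix is at least $\|\Sigma_k\|$. By (\ref{eq:small}),
\begin{equation}\label{eq:sigma}
\int_0^v\E\|\Sigma_k\|^2d\sigma\le\E|\hat F_{s,v}|^2=O(vd).
\end{equation}

From (\ref{eq:factor}) and the scalar inequality $(\sqrt\lambda-1)^2\le|\lambda-1|$,
\begin{align*}
\|\Gamma_k-C_k\|^2
&\le2\tr\big[C_k'\Sigma_kC_k(\Theta_k^{1/2}-I)^2\big]+2\|\Sigma_k^{1/2}-I\|^2\\
&\le2\|\Sigma_k\|\,\|\Theta_k-I\|+2\|\Sigma_k^{1/2}-I\|^2 .
\end{align*}
Write $\langle X\rangle:=\int_0^v\!\int_0^v\E X\,ds\,w(\sigma)\,d\sigma$. By the
Cauchy-Schwarz inequality, (\ref{eq:sigma}), and (\ref{eq:theta}),
\[
\big\langle\|\Sigma_k\|\,\|\Theta_k-I\|\big\rangle^2\le
\big\langle(\sigma_0+\sigma)\|\Sigma_k\|^2\big\rangle
\Big\langle\frac{\|\Theta_k-I\|^2}{\sigma_0+\sigma}\Big\rangle
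=O(v^2d/L)\cdot O(d).
\]
Together with (\ref{eq:small}), this gives
$\langle\|\Gamma-C\|^2\rangle=O(vd\,L^{-1/2})$. Since
$\langle\|C\|^2\rangle\le Kvd$, we conclude that
\[
\langle\phi(\Gamma)\rangle=\langle\phi(C)\rangle+O(vd\,L^{-1/4}).
\]

Finally, $\phi(C)$ is affine in each block $C_k$, and every contraction is a convex
combination of orthogonal matrices. So the minimum of $\phi$ over contractions is
attained at orthogonal matrices $U_k$. For these,
\[
\phi(U)=\|\Pi U\|^2-pd\ge d\big(\nu(\Pi)-p\big).
\]
Hence $\langle\phi(C)\rangle\ge vd(\nu(\Pi)-p)$. Adding the three terms proves the
proposition.
\end{pf}

\section{Converse for arbitrary feedback codes}\label{sec:conv}

We now prove Theorem \ref{th:code} ii). Suppose that its conclusion fails for one
of the two channels at some small $\theta$. Then there is a code that satisfies
(\ref{eq:power}) and has the following properties:
\begin{itemize}
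\item $\sum_{k\ge1}R_k\ge KR^*-v^4$;
\item in the case of $\FI$, also $R_0\ge R_0^*-v^4$;
\item $H(W_k|y_k^n)\le v^4n$ for every receiver, by Fano's inequality.
\end{itemize}
In this section, implied constants depend only on $K$, $r$, and $q$, and not on
the code.

Sums over $k$ run from $1$ to $K$. Let $W:=(W_1,\dots,W_K)$ and
$y_t:=(y_{1,t},\dots,y_{K,t})$. Let $\mathcal H_t$ consist of $W$ and all outputs
before time $t$, including those of receiver $0$ if it is present. Put $d:=rn$, and
for a process $\xi$ write $\nrm\xi^2:=\frac1d\sum_t\E|\xi_t|^2$. Then
(\ref{eq:power}) reads
\begin{equation}\label{eq:ab}
\alpha\le\bar\eta\beta,\qquad\text{where}\quad
\alpha:=\nrm x^2-KP,\quad \beta:=b-\nrm{\Pi x}^2 .
\end{equation}

\subsection{The parties}

Let $F_k:=y_k^n/\sqrt{1+P}$. Draw $G_{k,t}$ from the conditional law of $z_{k,t}$
given $(W_k,y_k^t)$, with fresh randomness for each $k$ and $t$. Party $k$ holds
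\[
\Omega_k:=(W_k,\;y_k^n,\;G_{k,1},\dots,G_{k,n}).
\]
Given $(W_k,y_k^{t-1},G_k^{t-1})$, the variable $G_{k,t}$ has the same law as
$z_{k,t}$, namely $\calN(0,I_r)$. So $G_k\sim\calN(0,I_d)$, as Section
\ref{sec:nec} requires. The fresh randomness does not change the total correlation
of the parties.

We measure information in units of $d/2$, and define
\begin{align*}
D_k&:=\tfrac2dD(\bbP_{F_k}\|\gamma),&
I_k&:=\tfrac2d\textstyle\sum_tI(x_{k,t};y_{k,t}|W_k,y_k^{t-1}),\\
\calT&:=\tfrac2d\TC(\Omega),&
J&:=\tfrac2d\textstyle\sum_tI(x_t;y_t|\mathcal H_t).
\end{align*}
We also put
\[
\calE:=\frac1d\sum_t\E\big|\bar x_t-\E[\bar x_t|y_t,\mathcal H_t]\big|^2,\qquad
\Sigma:=\frac1{n(1+P)}\sum_t\E\,y_ty_t' .
\]
Since $z_t$ is independent of $x_t$,
\begin{equation}\label{eq:Pix}
\nrm{\Pi x}^2=\tfrac{1+P}r\tr(\Pi\Sigma)-p .
\end{equation}

\subsection{Structure of a code at the target rates}

\begin{prop}\label{prop:struct}
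The parties satisfy (\ref{eq:hyp}) with $c_0$ depending only on $K$, $r$, and $q$.
Moreover, $\sum_kD_k=O(v^{5/2})$ and $\beta\ge-O(v^{3/2})$.
\end{prop}

\begin{pf}
1) \emph{Receivers $1,\dots,K$.} From the definitions,
\[
\tfrac2dI(W_k;y_k^n)=\log(1+P)+\frac{\nrm{x_k}^2-P}{1+P}-D_k-I_k .
\]
Summing over $k$ and using Fano's inequality, we get
\begin{equation}\label{eq:weak}
\sum_k(I_k+D_k)\le K\log(1+v)+\frac\alpha{1+P}+O(v^4).
\end{equation}

2) \emph{The common disturbance.} We claim that
\begin{equation}\label{eq:J}
J\ge\log(1+Kv)-O(v^4),\qquad \calE\ge ve^{-J}-O(v^4).
\end{equation}
For $\FC$, condition also on $u_t$. Since $\zeta_t$ is independent of $u_t$ and
$\mathcal H_t$, we get $J\ge\log(1+Kv)$ and $\calE\ge v/(1+Kv)$. These imply
(\ref{eq:J}).

For $\FI$, give receiver $0$ the other messages and outputs, as in \cite{ol}. By
the chain rule and the Gaussian entropy bound,
\[
\log(1+g^2v)-O(v^4)\le\tfrac2d\sum_tI(x_t;y_t,y_{0,t}|\mathcal H_t)
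\le J+\log(1+g^2\calE).
\]
Since $g^{-2}=v^4$, this gives the second inequality of (\ref{eq:J}). Next apply
(\ref{eq:stam}) to the channel $\sqrt K\bar y_t=\sqrt K\bar x_t+\sqrt K\bar z_t$,
conditioned on $\mathcal H_t$ and on the differences $y_{k,t}-\bar y_t$. The noise
$\bar z_t$ is independent of $x_t$ and of this conditioning. Averaging over $t$
gives $K\calE\le1-e^{-J}$. The two bounds on $\calE$ together give the first
inequality of (\ref{eq:J}).

3) \emph{Total correlation.} We have
$\TC(\Omega)=\sum_kh(y_k^n|W_k)-h(y^n|W)$ and
$h(y^n|W)\ge\sum_th(y_t|\mathcal H_t)$. Hence $0\le\calT\le\sum_kI_k-J$. By
(\ref{eq:weak}) and (\ref{eq:J}),
\begin{equation}\label{eq:T}
\calT+\sum_kD_k\le\binom K2v^2+\frac\alpha{1+P}+O(v^3).
\end{equation}
The left side is at least $\frac2dD(\bbP_F\|\gamma)$. By the Gaussian entropy bound
this is at least $\frac1r\tr(\Sigma-I-\log\Sigma)$. The right side is small, since
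$\alpha\le\bar\eta b$. With $\alpha_+:=\max(\alpha,0)$, we obtain
$\|\Sigma-I\|=O(v+\sqrt{\alpha_+})$. Then (\ref{eq:Pix}) gives
$\beta=O(v+\sqrt{\alpha_+})$. As $\bar\eta=O(v^{3/2})$, (\ref{eq:ab}) now implies
\begin{equation}\label{eq:alpha}
\alpha\le O(v^{5/2}).
\end{equation}
So (\ref{eq:T}) gives the first condition in (\ref{eq:hyp}). Also
$J\le\sum_kI_k\le Kv+O(v^2)$, and thus $\calE\ge v-O(v^2)$.

4) \emph{Correlation of the $G_k$.} Let $e_{k,t}:=x_{k,t}-\E[x_{k,t}|W_k,y_k^t]$.
Then $\E[z_{k,t}|W_k,y_k^t]=z_{k,t}+e_{k,t}$. For $j\ne k$, the noise $z_{j,t}$ is
independent of $(z_{k,t},e_{k,t})$. Therefore
\[
\E\,G_{j,t}'G_{k,t}=\E(z_{j,t}+e_{j,t})'(z_{k,t}+e_{k,t})=\E\,e_{j,t}'e_{k,t}.
\]
By (\ref{eq:stam}), $\nrm{e_k}^2\le I_k$. Moreover, $\frac1K\sum_ke_{k,t}$ is the
error of an estimate of $\bar x_t$ from $(y_t,\mathcal H_t)$. So
$\nrm{\sum_ke_k}^2\ge K^2\calE$, and
\begin{equation}\label{eq:GG}
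\frac1d\sum_{j\ne k}\E\,G_j'G_k\ge K^2\calE-\sum_kI_k\ge K(K-1)v-O(v^2).
\end{equation}

5) \emph{Conclusion.} From (\ref{eq:tilt}) we have
$\frac2d\log Z=\binom K2v^2+O(v^3)$ and
\[
\tfrac2d\Delta=\calT-\frac vd\sum_{j\ne k}\E\,G_j'G_k+\tfrac2d\log Z .
\]
Insert (\ref{eq:T}) and (\ref{eq:GG}). The terms of order $v^2$ cancel, and we get
\[
0\le\tfrac2d\Delta+\sum_kD_k\le\frac\alpha{1+P}+O(v^3).
\]
By (\ref{eq:alpha}), both $\Delta/d$ and $\sum_kD_k$ are $O(v^{5/2})$. The same
inequality gives $\alpha\ge-O(v^3)$, and hence
$\beta\ge\alpha/\bar\eta\ge-O(v^{3/2})$.
\end{pf}

\subsection{Completion of the converse}

Since $D_k=O(v^{5/2})$, the diagonal blocks of $\Sigma$ equal $I+O(v^{5/4})$. The
off-diagonal blocks contribute $\E\phi(F)/d$ to $\frac1r\tr(\Pi\Sigma)$.
Propositions \ref{prop:est} and \ref{prop:struct} therefore give
\[
\tfrac1r\tr(\Pi\Sigma)\ge p(1-v)+v\,\nu(\Pi)-o(v).
\]
Substitute this in (\ref{eq:Pix}), and recall that $1+P=(1+q)(1+v)$ and
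$b=qp+3Kv$. We obtain
\[
\beta\le v\big(3K-(1+q)\nu(\Pi)\big)+o(v).
\]
If $q\,\nu(\Pi)\ge3K$, the coefficient of $v$ is strictly negative. For small
$\theta$ this contradicts $\beta\ge-O(v^{3/2})$. This proves Theorem
\ref{th:code} ii).

\section{Uncomputability of the feedback capacity}\label{sec:unc}

We prove Theorem \ref{th:main}. Suppose first that there is an outer-bounding
algorithm for the quantity in part i). Given a Turing machine, compute $\Pi$ by
Proposition \ref{prop:halt}. Run the algorithm on $\FI$ for all rational $q$,
$\theta$, and $\mu$ in parallel. Stop as soon as a printed bound is found to be
strictly below
\[
\mu_0R_0^*+\sum_{k\ge1}\mu_kR^* .
\]
This number is computable, so a strict inequality is detected in finite time.

If the machine halts, then $\nu(\Pi)=0$, and by Theorem \ref{th:code} i) the search
never stops. If the machine does not halt, then $\nu(\Pi)>0$. By Theorem
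\ref{th:code} ii), the target tuple lies outside the capacity region for some $q$
and $\theta$. It is then strictly separated from the region by rational weights in
$[0,1]$, so the search stops. Running the search alongside the machine would
decide the halting problem. Hence the algorithm does not exist.

For part ii), run the same search on $\FC$ with the threshold $KR^*$. Here the
operator norms of $H-I$ and $K_n-I$ are at most $\eta$ and $Kv$. We restrict the
search to those $\theta$ for which both are below $\epsilon$. In both parts, the
two forms of Proposition \ref{prop:halt} give the stated restrictions on the
receivers.

It remains to treat approximation to within $c$ nats, where we may take $c$ to be
an integer. Place $j$ independent copies of a channel side by side, and multiply
the power budget by $j$. Either keep all receivers, repeating the weights, or merge
the $j$ copies of each receiver into one. The first choice preserves the number of
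antennas per receiver, and the second preserves the number of receivers. In both
cases the new capacity is $jC_\mu$:
\begin{itemize}
\item It is at least $jC_\mu$, since the copies can be used separately.
\item It is at most $jC_\mu$, since one use of the new channel can be simulated by
$j$ successive uses of the old one, with each receiver acting for all its copies.
\end{itemize}
If an algorithm returns $\rho_j$ with $|\rho_j-jC_\mu|\le c$, then the numbers
$(\rho_j+c)/j$ are upper bounds that converge to $C_\mu$. We have just excluded
this. Theorem \ref{th:main} is proved.

\begin{remark}\rm
The code for $\FC$ is linear. The search above therefore works unchanged for the
best sum rate of linear feedback codes. That quantity has no outer-bounding
algorithm either.
\end{remark}

\begin{remark}\rm
Fix a sound axiom system whose proofs can be enumerated and which can express
statements about capacity. Then some true inequality $C_\mu<\rho$, with rational
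$\rho$ and a rational Gaussian broadcast channel, has no proof in that system.
Otherwise, listing all proofs would be an outer-bounding algorithm.
\end{remark}

\section{Conclusions and future work}\label{sec:concl}

We proved that the capacity region of the Gaussian broadcast channel with feedback
is uncomputable. With one receiver, the state matrix of the Kalman filter code can
be found by a finite-dimensional search. With several receivers, the state matrices
must satisfy joint linear relations, and these relations can encode any Turing
machine. An estimation argument shows that nonlinear codes are subject to the same
relations.

The result has three limitations. First, it concerns algorithms for a class of
channels, and it does not exhibit a single channel whose capacity is an
uncomputable number. Second, the number of transmit antennas is unbounded, and
nothing is claimed for one transmit antenna or for two receivers. Third, with
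independent noises the proof uses unequal weights, so it does not cover the sum
capacity. These cases are left open, as is the corresponding question for the
multi-antenna Gaussian multiple access channel with feedback.

\appendices

\section{Facts on estimation in Gaussian noise}\label{app:filt}

Let $S\in\bbR^d$ and $F$ be square-integrable random vectors, and let $\calC$ be
side information. Let $V_s=sS+B_s$, where the standard Brownian motion $B$ is
independent of $(S,F,\calC)$. The value $V_s$ is a sufficient statistic for the
path up to time $s$. The innovation $d\hat B_s:=dV_s-\E[S|V_s,\calC]\,ds$ is a
Brownian motion, and the filtering equation \cite[Ch.~8]{ls} reads
\begin{equation}\label{eq:filt}
d\,\E[F|V_s,\calC]=\Cov(F,S|V_s,\calC)\,d\hat B_s .
\end{equation}
The relation between mutual information and MMSE \cite{gsv} is
\begin{equation}\label{eq:immse}
I(S;V_s|\calC)=\frac12\int_0^s\E\tr\Cov(S|V_\tau,\calC)\,d\tau .
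\end{equation}
If a law $\bbP$ has mean $\mu$ and covariance $\Sigma$, then the Gaussian entropy
bound gives
\begin{equation}\label{eq:maxent}
2D(\bbP\|\gamma)\ge|\mu|^2+\tr(\Sigma-I-\log\Sigma)\ge|\mu|^2+\|\Sigma^{1/2}-I\|^2 .
\end{equation}

Put $\varepsilon(s):=\frac1d\E\tr\Cov(S|V_s,\calC)$. By (\ref{eq:filt}), its
derivative is $-\frac1d\E\|\Cov(S|V_s,\calC)\|^2$, which is at most
$-\varepsilon(s)^2$. So $1/\varepsilon(s)\le1/\varepsilon(1)-(1-s)$ for $s\le1$.
Then (\ref{eq:immse}) gives the following form of Stam's inequality \cite{stam}:
\begin{equation}\label{eq:stam}
\tfrac2dI(S;V_1|\calC)\ge-\log\big(1-\varepsilon(1)\big)\ge\varepsilon(1).
\end{equation}

The next lemma says that a nearly Gaussian prior has an error covariance close to
the solution of the Riccati equation.

\begin{lemma}\label{lem:cov}
Suppose that $\E\,D(\bbP_{S|\calC}\|\calN(\mu,\kappa I))\le\delta$, where $\mu$ is
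a square-integrable function of $\calC$ and $\kappa>0$. Let
$\kappa_s:=\kappa/(1+\kappa s)$. Then
\[
\int_0^v\E\big\|\Cov(S|V_s,\calC)-\kappa_sI\big\|^2ds\le2\kappa(1+\kappa v)\,\delta .
\]
\end{lemma}

\begin{pf}
Under the Gaussian prior, the posterior would be $\calN(\mu_s,\kappa_sI)$ with
$\mu_s:=\kappa_s(\mu/\kappa+V_s)$. By the chain rule, the true posterior has mean
divergence at most $\delta$ from this law. With $\hat S_s:=\E[S|V_s,\calC]$,
(\ref{eq:maxent}) gives $\E|\hat S_v-\mu_v|^2\le2\kappa_v\delta$. Now let
\[
X_s:=(\hat S_s-\mu_s)/\kappa_s=(1/\kappa+s)\hat S_s-\mu/\kappa-V_s .
\]
By (\ref{eq:filt}), $dX_s=\kappa_s^{-1}(\Cov(S|V_s,\calC)-\kappa_sI)\,d\hat B_s$.
Since $\kappa_s\le\kappa$, the It\^o isometry bounds the integral in the lemma by
$\kappa^2\E|X_v|^2\le2\kappa^2\delta/\kappa_v$.
\end{pf}

\section{Proof of Proposition \ref{prop:halt}: Encoding a Turing machine}\label{app:halt}

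Let $\tau$ denote the normalized trace. A \emph{projective measurement} is a family
of orthogonal projections that sum to $I$. We use the theorem MIP$^*$\,=\,RE of Ji,
Natarajan, Vidick, Wright, and Yuen \cite{mip} in its form for synchronous games
(see also \cite{gh}).

\begin{quote}
There is an algorithm that maps a Turing machine to finite sets $\mathcal X$,
$\mathcal A$, and $\mathcal B\subseteq(\mathcal X\times\mathcal A)^2$ with the
following property. Consider the infimum of
\begin{equation}\label{eq:game}
\sum_{(x,a,y,b)\in\mathcal B}\tau(P_a^xP_b^y)
\end{equation}
over all $m$ and all projective measurements $(P_a^x)_{a\in\mathcal A}$,
$x\in\mathcal X$, on $\bbC^m$. It equals $0$ if the machine halts, and it is at
least $1/2$ otherwise.
\end{quote}

Here $\mathcal B$ is the set of losing combinations of questions and answers, so
(\ref{eq:game}) bounds the losing probability from above. We add to $\mathcal B$
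all tuples $(x,a,x,b)$ with $a\ne b$, which does not change (\ref{eq:game}).

We work with sequences of matrices whose sizes are fixed multiples of $m$, and we
write $X\approx Y$ if $\|X-Y\|^2/m\to0$. This relation is preserved under
multiplication by matrices of bounded operator norm. By the polar decomposition, a
square matrix $X$ with $XX^*\approx I$ is $\approx$ a unitary matrix, which can be
taken orthogonal if $X$ is real. A homogeneous linear system holds up to $\approx$
if and only if the projection of the unknowns onto its row space is $\approx0$. It
therefore suffices to write down rational linear systems, and to let $\Pi$ be the
projector onto the row space.

\subsection{A system in unitary matrices}

Take unknowns $T_0$ and $T_a^x$ subject to $\sum_aT_a^x=T_0$ for each $x$. Consider
the linear forms
\begin{equation}\label{eq:forms}
T_0,\qquad T_0-2T_a^x,\qquad T_0-(1-i)T_a^x,\qquad
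T_0-2T_a^x-2T_b^y\quad\big((x,a,y,b)\in\mathcal B\big).
\end{equation}
Their values on complex scalars form a subspace $\calL_0$. We claim that the
machine halts if and only if there are unitary matrices $V_k$, one for each form,
that satisfy the equations of $\calL_0$ up to $\approx$.

Suppose the machine halts. Take $T_0=I$ and $T_a^x=P_a^x$, with (\ref{eq:game})
tending to zero. The forms of the first three kinds are unitary. A form
$X=I-2P-2Q$ of the last kind is Hermitian, and $X^2-I=4(PQ+QP)$. Since
$\|PQ\|^2/m=\tau(PQ)\to0$, this form is $\approx$ a unitary matrix.

Conversely, suppose that the forms (\ref{eq:forms}) are $\approx$ unitary for some
matrices $T$. After a unitary multiplication on the right, $T_0\approx I$. Let $V$
be the unitary matrix with $V\approx T_0-2T_a^x$. The matrix
$X:=\frac{1+i}2I+\frac{1-i}2V$ is $\approx T_0-(1-i)T_a^x$, and
$X^*X=I-\frac i2(V-V^*)$. Hence $V\approx V^*$. Rounding the eigenvalues of $V$ to
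$\pm1$ gives a projection $P_a^x\approx T_a^x$.

The forms of the last kind now give $\tau(P_a^xP_b^y)\to0$ on $\mathcal B$. In
particular $P_a^xP_b^x\approx0$ for $a\ne b$, and we also have
$\sum_aP_a^x\approx I$. To obtain exact measurements, fix $x$ and label
$\mathcal A$ by consecutive integers. Let $X:=\sum_aaP_a^x$, and let $Q_a$ be the
spectral projection of $X$ for the eigenvalues whose nearest label is $a$. Then
\[
\|(I-Q_a)P_a^x\|\le2\|(X-aI)P_a^x\|,
\]
so $Q_aP_a^x\approx P_a^x$, and $Q_aP_b^x\approx0$ for $b\ne a$. Hence
$Q_a\approx Q_a\sum_bP_b^x\approx P_a^x$. These measurements make (\ref{eq:game})
tend to zero, so the machine halts.

\subsection{Receivers with one complex antenna}

A real-linear map of $\bbC^m$ has the form $\xi\mapsto M\xi+N\bar\xi$, where here
the bar denotes complex conjugation. We represent it by $R:=[M,N]$. Multiplying the
map on the left by a complex number multiplies $R$ by that number. The map is
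orthogonal exactly when it preserves the standard complex Gaussian law, that is,
when
\begin{equation}\label{eq:orth}
RR^*=I,\qquad MN'+NM'=0 .
\end{equation}

Take one real-linear unknown $R_k$ for each form in (\ref{eq:forms}), subject to
the equations of $\calL_0$. Add one free unknown $R_\circ$. For each $k$, add two
unknowns that are required to equal
\begin{equation}\label{eq:mix}
\tfrac35R_k+\tfrac45R_\circ\qquad\text{and}\qquad\tfrac35R_k+\tfrac45iR_\circ .
\end{equation}
This is a complex linear system with $r=2$. Let $\Pi_0$ be its projector.

Given unitary matrices $V_k$ as above, put
\[
R_k:=\Big[\begin{pmatrix}V_k&0\\0&V_k'\end{pmatrix},\;0\Big],\qquad
R_\circ:=\Big[0,\;\begin{pmatrix}0&I\\-I&0\end{pmatrix}\Big].
\]
These matrices and the combinations (\ref{eq:mix}) satisfy (\ref{eq:orth}). Hence
$\nu(\Pi_0)=0$.

Conversely, suppose that $\nu(\Pi_0)=0$. The first identity in (\ref{eq:orth}),
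applied to both combinations (\ref{eq:mix}), gives $R_kR_\circ^*\approx0$. Let the
columns of the $2m\times m$ matrix $X$ be an orthonormal basis of the kernel of
$R_\circ$, so that $XX^*=I-R_\circ^*R_\circ$. The square matrices $R_kX$ satisfy
$(R_kX)(R_kX)^*\approx I$. They are thus $\approx$ unitary, and they satisfy the
equations of $\calL_0$ up to $\approx$. This proves part i).

\subsection{Five receivers}

Start from the preceding system. Add at least one unconstrained unknown, in such a
way that the number $K_0$ of unknowns becomes a perfect square. We still write
$\Pi_0$ for the projector. Let $r:=4K_0$ and
$\bbR^r=\bbR^{2K_0}\oplus\bbR^{2K_0}$. Each index $k\le K_0$ owns two coordinates
in each summand. Define the following rational matrices.
\begin{itemize}
\item $D$ and $E$ are diagonal. On the four coordinates of index $k$ they equal
$\cos\varphi_k$ and $\sin\varphi_k$. The angles $\varphi_k\in(0,\pi/2)$ are
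distinct and have rational sines and cosines.
\item $Q:=\Pi_0\oplus I$.
\item $e$ is the $r\times2$ matrix that selects the two coordinates of an
unconstrained unknown in the first summand. Thus $Qe=0$ and $e'e=I$.
\item $f$ is the $r\times2$ matrix that vanishes in the first summand and consists
of $K_0$ stacked copies of $K_0^{-1/2}I_2$ in the second. Thus $f'f=I$.
\end{itemize}
The new system, in five orthogonal matrices of size $rm$, is
\begin{equation}\label{eq:five}
U_3=\tfrac35U_2+\tfrac45U_1,\qquad U_4=DU_2+EU_1,\qquad QU_5=QU_2,\qquad
e'U_5=f'U_1 .
\end{equation}
After an orthogonal multiplication on the right, we may assume $U_1=I$.

Suppose that (\ref{eq:five}) holds up to $\approx$. Orthogonality of $U_3$ gives
$U_2'\approx-U_2$. Orthogonality of $U_4$ then gives $DU_2E\approx EU_2D$. Since
$\sin(\varphi_j-\varphi_k)\ne0$ for $j\ne k$, the blocks of $U_2$ between different
indices are $\approx0$. Orthogonality of $U_5$ gives
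\[
QU_2f\approx QU_5U_5'e=0 .
\]
Let $X_k$ be the block of $U_2$ that maps index $k$ of the second summand to index
$k$ of the first. Let $Y_k$ be the block that maps it to index $k$ of the second.
The last relation says that $Y_k\approx0$, and that the $X_k$ satisfy the system
$\Pi_0$ up to $\approx$. The columns of $U_2$ are orthonormal, so
$X_k'X_k\approx I$. Hence $\nu(\Pi_0)=0$.

Conversely, let orthogonal matrices $X_k$ satisfy the system $\Pi_0$ up to
$\approx$. Put $X:=\bigoplus_kX_k$ and
\[
U_2:=\begin{pmatrix}0&X\\-X'&0\end{pmatrix}.
\]
Then $U_3$ and $U_4$, defined by (\ref{eq:five}), are orthogonal, and
$QU_2f\approx0$. The matrix $Y:=QU_2+ef'$ has its range inside that of the
projector $Q+ee'$, and $YY'\approx Q+ee'$. By the polar decomposition,
$Y\approx(Q+ee')U_5$ for an orthogonal matrix $U_5$. This $U_5$ satisfies the last
two equations of (\ref{eq:five}) up to $\approx$. This proves part ii).

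\end{document}
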